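# What does belief propagation find from a random start?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Belief propagation in the sparse stochastic block model is usually started from a small random perturbation of its uninformative fixed point. The perturbation needs logarithmically many iterations to grow, and by then the messages have travelled round many cycles of the graph. Does the algorithm still find the communities?

Decelle, Krzakala, Moore and Zdeborová conjectured that it does so everywhere above the Kesten–Stigum threshold. We prove this for the full nonlinear parallel iteration and polynomially small perturbations of size $o(n^{-1/2})$. The number and sizes of the communities are arbitrary, and planted colourings are included. The result follows from a limit theorem: the output follows an unstable family of solutions of density evolution, evaluated at a Gaussian random matrix. The theorem also covers perturbations of size exactly $n^{-1/2}$. There, with positive probability, the algorithm comes arbitrarily close to the Bayesian fixed point reached from infinitesimal Gaussian side information.

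## 1 Introduction

In the sparse stochastic block model, $n$ vertices receive independent labels $\sigma_i\in\{1,\dots,q\}$ with a positive distribution $\pi$. Given the labels, each pair $i,j$ is joined independently with probability
$$\frac dn\,P_{\sigma_i\sigma_j}.$$
The matrix $P$ is symmetric and nonnegative, and $\sum_bP_{ab}\pi_b=1$, so that degrees say nothing about labels. To estimate the labels, Decelle et al. [8] proposed the belief propagation (BP) iteration
$$\psi^{t+1}_{i\to j}(a)\propto\pi_a\exp\Big(-\frac dn\sum_k(P\psi^t_k)_a\Big)\prod_{k\in\partial i\setminus j}(P\psi^t_{k\to i})_a.\tag{1}$$
The output $\psi_i^{t+1}$ is given by the same formula, with the product over all neighbours of $i$. The choice $\psi\equiv\pi$ is a fixed point. They conjectured that BP, started from a random perturbation of it, finds the communities whenever the Kesten–Stigum condition holds; see also [16, Conjecture 7.1(2)].

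The threshold has since been reached by other algorithms, cf. [14], [18] for two communities and [1], [4] for more. Most of these are linearisations of (1), see also [11], [13]. Nonlinear BP has been analysed as a way of improving an estimate obtained by other means [9], [17], [20]. The strongest result of this kind known to us is that of Hopkins et al. [10]: for two symmetric communities, boundedly many steps from a rounded non-backtracking eigenvector give nearly optimal accuracy. For an uninformed start, Coja-Oghlan, Mossel and Vilenchik [7] treated 3-colourings of graphs with an exact regularity property and a spectral gap. For dense analogues cf. [5], [12].

Here we study (1) itself, from a start that carries no information. As in the treatment of density dependent branching processes by Chigansky, Jagers and Klebaner [6], a linear stage is joined to a deterministic nonlinear stage through a limit of rescaled iterates. Our spectral input comes from Bordenave, Lelarge and Massoulié [4].

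Two further estimates are needed, both at times when the computation tree no longer embeds in the graph. The first is that no single message becomes large prematurely (Lemma 4). Its proof is a leave-out argument, cf. [2], made uniform over all possible values of the unstable coordinates. The second is that the noise arriving at a vertex along different edges remains almost independent (Lemma 5). This uses a self-improving inequality, in the manner of local laws such as [3].

## 2 Mathematical setup

Give $\mathbb R^q$ the inner product of $L^2(\pi)$. The stochastic matrix $T_{ab}=P_{ab}\pi_b$ is self-adjoint, with orthonormal eigenvectors $\varphi_1=1,\varphi_2,\dots,\varphi_q$ and eigenvalues $\theta_k$. We assume throughout that
$$\theta:=\max_{k\ge2}|\theta_k|<1,\qquad \mu:=d\theta^2>1.\tag{2}$$
The first condition says that $T$ is irreducible and aperiodic. The second is the Kesten–Stigum condition. Let $Q$ be the projection on the constants and $V$ its kernel. Let $\Pi$ be the projection on $V_\theta=\operatorname{span}\{\varphi_k:|\theta_k|=\theta\}$.

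Represent a message by $x\in V$, through $\psi(x)_a\propto\pi_ae^{x_a}$, and put
$$f(x)=P\psi(x)-1,\qquad F(x)=(I-Q)\log P\psi(x).$$
Both maps vanish at $0$ and have derivative $T$ there. Their derivatives of every positive order are bounded, even when $P$ has zeros. Now (1) reads
$$X^{t+1}_{i\to j}=\sum_{k\in\partial i\setminus j}F(X^t_{k\to i})-\frac dn\sum_kf(X_k^t),\tag{3}$$
and similarly for $X_i^{t+1}$. We start from $X^0=\varepsilon z$. The $z_{i\to j}$ and $z_i$ are independent standard Gaussian vectors in $V$, independent of the labels and the graph, and for some constant $C$,
$$n^{-C}\le\varepsilon\le Cn^{-1/2}.$$

The deterministic counterpart of (3) is *density evolution*. For a family $\nu=(\nu_a)$ of laws on $V$, let $(\mathcal R\nu)_a$ be the law of
$$\sum_{j=1}^{\mathrm{Poi}(d)}F(X_j)-d\sum_b\pi_b\int f\,d\nu_b,\tag{4}$$
where the $X_j$ are independent with law $\sum_bT_{ab}\nu_b$. For a continuous function $g$ of a label and a probability vector, write
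$$\langle g\rangle_t=\frac1n\sum_ig(\sigma_i,\psi_i^t),\qquad\langle g,\nu\rangle=\sum_a\pi_a\int g(a,\psi(x))\,\nu_a(dx).$$
For a fixed number of steps the connection is classical, cf. [15], [19].

**Theorem 1.** *If, given the labelled graph, the initial values are independent and those sent by $i$ have law $\nu_{\sigma_i}$, then $\langle g\rangle_t\to\langle g,\mathcal R^t\nu\rangle$ in probability for each fixed $t$.*

Our initial law tends to the fixed point $\delta_0$, so nothing is seen at fixed times. The relevant time will be
$$\tau=\lfloor\log_\mu(\sqrt n/\varepsilon)\rfloor.$$

Near $\delta_0$, two quantities grow at rate $\mu$. The first is the array of conditional means $m(a)=\mathbb E[X\mid\sigma=a]$, an element of $\mathbb R^q\otimes V$. The linearisation of (4) multiplies it by
$$D=d(T-Q)\otimes T.$$
On $E=V_\theta\otimes V_\theta$ the map $D/\mu$ is an isometry. We write $\Theta=\Pi\otimes\Pi$ for the projection on $E$. It annihilates arrays that do not depend on $a$. Fix $\lambda\in(\sqrt\mu,\mu)$ exceeding the norm of $D$ on $E^\perp$.

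The second quantity is the variance. Let $\Lambda$ be the mean one martingale limit of the Poisson($d$) Galton–Watson process, and let $\zeta$ be an independent standard Gaussian vector in $V_\theta$. For $M\in E$ and $v\ge0$, let $\nu^0(M,v)_a$ be the law of $M(a)+\sqrt{v\Lambda}\,\zeta$. Section 3 shows that the limit
$$H(M,v)=\lim_{k\to\infty}\mathcal R^k\nu^0(D^{-k}M,\mu^{-k}v)\tag{5}$$
exists.

**Theorem 2.** *There are random elements $W_n\in E$ such that, for every fixed $J$ and every continuous $g$,*
$$\max_{0\le t\le\tau+J}\Big|\langle g\rangle_t-\big\langle g,H(\varepsilon n^{-1/2}D^tW_n,\ \varepsilon^2\mu^t)\big\rangle\Big|\xrightarrow[n\to\infty]{\mathbb P}0.$$
*Given the labels and the graph, $W_n$ is centred Gaussian. Its covariance converges in probability to $(\mu-1)^{-1}$ times the identity on $E$.*

**Remark 1.** If $\varepsilon\sqrt n\to0$, the second argument of $H$ vanishes in the limit. If $\varepsilon\asymp n^{-1/2}$, the two arguments are of the same order.

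Below, "w.h.p." means with probability tending to one.

**Corollary 1.** *Let $\varepsilon\sqrt n\to0$. There are $\rho,c>0$, depending only on the model, with the following property. Stop BP at the first $t$ for which $\frac1n\sum_i|\psi_i^t-\pi|_1\ge\rho$. Then w.h.p. $t=O(\log n)$, and for some labels $a,a',b$ the averages of $\psi^t_i(b)$ over the communities $a$ and $a'$ differ by at least $c$.*

This is weak recovery in the sense of [1]. For the second corollary, put $M_*=\sum_{|\theta_k|=\theta}\varphi_k\otimes\varphi_k$. We shall see that under $H(vM_*,v)$ the vector $\psi(X)$ is a true posterior distribution of the label. As $v\to\infty$ it converges in law to a nontrivial fixed point $\psi_*$ of the posterior recursion.

**Corollary 2.** *Let $\varepsilon=n^{-1/2}$. For every continuous $g$ and $\delta>0$ there are $j$ and $p>0$ such that, w.h.p. over the labelled graph,*
$$\mathbb P_z\big(|\langle g\rangle_{\tau+j}-\mathbb Eg(\sigma,\psi_*)|<\delta\big)\ge p.$$

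## 3 The limit function $H(M,v)$

### 3.1 Existence

Let $\operatorname{dist}(\nu,\nu')$ be the $\pi$-average of the transport distances between $\nu_a$ and $\nu'_a$, with cost $\min(1,|x-y|)$. This metric is complete. Coupling the summands in (4) shows that $\mathcal R$ is Lipschitz.

**Lemma 1.** *Let $X,X'$ be defined jointly with $\sigma\sim\pi$, with conditional laws $\nu,\nu'$ and conditional means $m,m'$. Put $a_0=\mu^{-k}$. Suppose that $\mathbb E|X|^p+\mathbb E|X'|^p\le C_pa_0^{p/2}$ for all $p\ge2$, and that*
$$|m|+|m'|+\|X-X'\|_{L^2}\le Ca_0,\qquad|\Theta(m-m')|\le Ca_0^{3/2}.$$
*Then $\operatorname{dist}(\mathcal R^k\nu,\mathcal R^k\nu')\le C'e^{-ck}$.*

*Proof.* Put $a_t=\mu^{t-k}$, fix a small $\gamma>0$, and consider $t\le(1-\gamma)k$. Write $F=T+N_F$. Modify (4) by evaluating $N_F$ at the nearest point of the ball of radius $r=k^{-3}$. The modified remainder is $Cr$-Lipschitz.

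Let $X^t$ follow the modified recursion, with conditional means $m_t$ and $L^2$ norm $s_t$. The variance formula for Poisson sums gives
$$|m_{t+1}-Dm_t|\le Cs_t^2,\qquad s_{t+1}\le|m_{t+1}|+(1+Cr)\sqrt\mu\,s_t.\tag{6}$$
Since $k\sqrt{a_t}\to0$, induction on $t$ yields the case $p=2$ of
$$|m_t|\le Cka_t,\qquad\mathbb E|X^t|^p\le C_pa_t^{p/2}.\tag{7}$$
For an integer $p\ge3$, expand the $p$th moment of the Poisson sum and use the bounds on lower moments. This gives
$$\mathbb E|X^{t+1}|^p\le d(\theta+Cr)^p\,\mathbb E|X^t|^p+C_pa_t^{p/2}.$$
As $d\theta^p<\mu^{p/2}$, (7) follows for all $p$. Hence $\mathbb P(|X^t|>r)$ decays faster than any exponential in $k$. Since $\mathcal R$ is Lipschitz, so does the effect of the modification.

Run the recursions for $X$ and $X'$ on the same tree, and put $e_t=\|X^t-X'^t\|_{L^2}/a_t$. The differences satisfy (6), with $Ca_t^{3/2}e_t$ in place of $Cs_t^2$. Splitting $m-m'$ between $E$ and $E^\perp$, we obtain
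$$e_t\le C(\lambda/\mu)^t+C\sqrt{a_0}+C\sum_{s<t}\sqrt{a_s}\,e_s.$$
Gronwall's inequality gives $a_te_t\le Ce^{-ck}$, with $c$ independent of $\gamma$. The remaining steps multiply the distance by at most $C^{\gamma k+1}$, with $C$ the Lipschitz constant of $\mathcal R$. Taking $\gamma$ small proves the lemma. ∎

Since $\Lambda$ has the law of $d^{-1}\sum_{j\le\mathrm{Poi}(d)}\Lambda_j$, the sum $\sum_jT\sqrt{v\Lambda_j}\,\zeta_j$ has the law of $\sqrt{\mu v\Lambda}\,\zeta$. This couples
$$\mathcal R\nu^0(D^{-k-1}M,\mu^{-k-1}v)\quad\text{with}\quad\nu^0(D^{-k}M,\mu^{-k}v)$$
within $O(\mu^{-k})$ in $L^2$. The noise is independent of the labels, so the two arrays of means differ by a constant array plus $O(\mu^{-3k/2})$. Lemma 1 applies. Thus (5) exists and, uniformly on bounded sets,
$$\operatorname{dist}\big(H(M,v),\mathcal R^k\nu^0(D^{-k}M,\mu^{-k}v)\big)\le Ce^{-ck}.\tag{8}$$

### 3.2 Continuity and the functional equation

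By (8), $H$ is continuous. Also $H(0,0)=\delta_0$, and applying $\mathcal R$ to (5) gives
$$\mathcal RH(M,v)=H(DM,\mu v).\tag{9}$$

### 3.3 Behaviour near the origin

Let $\Omega(M,v)$ be the projection on $E$ of the array $a\mapsto\int(\psi(x)/\pi-1)\,H(M,v)_a(dx)$. We claim that
$$\Omega(M,v)=M+O\big((|M|+v)^{4/3}\big).\tag{10}$$

Suppose that $|M|+v\asymp\mu^{-j}$. Take for $k$ a fixed multiple of $j$, so large that the error in (8) is $O(\mu^{-2j})$. The bounds (7), with $k+j$ in place of $k$, hold for $t\le k$.

On the same tree, let $Z^t$ follow the linear recursion $Z^{t+1}=\sum TZ^t_i$, started from the noise alone. It is independent of the label, and
$$\|X^{t+1}-Z^{t+1}\|_{L^2}\le|m_{t+1}|+\sqrt\mu\,\|X^t-Z^t\|_{L^2}+C\|X^t\|_{L^4}^2.$$
So $\|X^t-Z^t\|_{L^2}\le Cka_t$. The conditional means of the nonlinear terms are therefore independent of the label, up to $O(ka_t^{3/2})$. It follows that $\Theta m_{t+1}=D\Theta m_t+O(ka_t^{3/2})$, and hence $\Theta m_k=M+O(k\mu^{-3j/2})$. The same argument applies to the remainder in $\psi(x)/\pi-1=x+O(|x|^2)$, and (10) follows.

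### 3.4 Monotonicity

Consider the Poisson($d$) tree with labels transmitted by $T$. Put $s=\mu^{-k}v$. At each vertex of generation $k$, independently, observe the pair
$$\big(\Lambda,\ \sqrt{s\Lambda}\,M_*(\sigma)+\zeta\big).$$
The centred log-likelihood of this observation is $s\Lambda M_*(\sigma)+\sqrt{s\Lambda}\,\zeta-s\Lambda x_0$, for a fixed $x_0\in V$.

A posterior has mean $\pi$, so the last term of (4) vanishes for such laws, and $\mathcal R^k$ computes the posterior of the root. By Lemma 1, its law tends to $H(vM_*,v)$. Thus $\mathbb P(\sigma=a\mid\psi)=\psi(a)$ under this limit.

Decreasing $v$ amounts to adding noise to the observations. The law of $\psi$ therefore increases with $v$ in the convex order, and $(\sigma,\psi)$ has a weak limit $(\sigma,\psi_*)$ as $v\to\infty$. It is nontrivial by (10). By (9), it is a fixed point of the recursion $\psi(a)\propto\pi_a\prod_j(P\psi_j)_a$. Passing to the limit is legitimate because the true label has positive posterior weight almost surely, so the normalising constant is positive.

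## 4 Proofs

The *coordinates* of $X^t$ are the directed edges and the vertices. The *tail* of both $i\to j$ and $i$ is $i$, and $\bar e$ is the reverse of the edge $e$. We write $|x|_2$ for the Euclidean norm, $\|x\|=|x|_2/\sqrt n$, and $\|x\|_\infty$ for the maximum norm. Define
$$(Bx)_{i\to j}=\sum_{k\in\partial i\setminus j}x_{k\to i},\qquad(Bx)_i=\sum_{k\in\partial i}x_{k\to i},$$
$$(\chi\varphi)_u=\varphi(\sigma_{\mathrm{tail}(u)}),\qquad(\alpha x)(a)=\frac1{n\pi_a}\sum_{i:\sigma_i=a}x_i.$$
The centred non-backtracking matrix is $K=B-d\chi T\alpha$. These operators act componentwise on $V$-valued vectors. With $\tilde K=K\otimes T$ and $N_f=f-T$, the recursion (3) becomes
$$X^{t+1}=LX^t+\mathcal N(X^t),\qquad L=\tilde K+\chi D\alpha,\qquad\mathcal N=BN_F-d\chi Q\alpha N_f.\tag{11}$$

Fix $A\ge1$ with $2(\tau+J)\le A\log n$. Times are at most $A\log n$ unless stated otherwise. We write $U\prec U'$, or $U=O_\prec(U')$, if for every $\eta>0$, w.h.p., $|U|\le n^\eta U'$ simultaneously for all values of the indices involved. Put $\ell=\lfloor\kappa\log n\rfloor$, where $\kappa>0$ is so small that each factor $C^\ell$ below is at most $n^{1/1000}$.

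### 4.1 Local estimates

We use two standard facts, cf. [4, Section 9].

**(L1)** W.h.p. all degrees are at most $\log n$. Every ball of radius $t\le10\ell$ has $O_\prec(d^t)$ vertices and at most one cycle. At most $\sqrt n$ balls of radius $10\ell$ contain a cycle.

**(L2)** Let a function of the labelled ball of radius $10\ell$ be bounded by $n^{1/100}$. Except with probability $O(n^{-1/20})$, its average over the vertices is within $O(n^{-1/5})$ of its expectation on the labelled Poisson tree.

The second follows from Chebyshev's inequality, after coupling two balls with independent trees.

In a graph with at most one cycle, two vertices are joined by at most $2t+1$ non-backtracking walks of length $t$. Hence, for $t\le3\ell$, the row and column sums of $B^t$ are $O_\prec(d^t)$, and its rows have Euclidean norm $O_\prec(d^{t/2})$. By submultiplicativity, $\|B^t\|\prec d^t$ for $t=O(\log n)$. Also
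$$\|\mathcal N(x)-\mathcal N(x')\|\prec(\|x\|_\infty+\|x'\|_\infty)\|x-x'\|.\tag{12}$$

On the tree, the sum of $\varphi_k$ over generation $t+1$ equals $d\theta_k$ times the sum over generation $t$, plus a martingale difference of variance $d^{t+1}$. These differences are uncorrelated for different $k$. So (L1) and (L2) give, for $t\le3\ell$ and up to errors $O(n^{-1/5})$,
$$\begin{gathered}\alpha B^t\chi=(dT)^t,\qquad\|B^{t+1}\chi\varphi_k-d\theta_kB^t\chi\varphi_k\|^2=(d+1)d^{t+1},\\ \frac1n\sum_e(B^t\chi\varphi_k)_e(B^t\chi\varphi_l)_e=\delta_{kl}\sum_{s=0}^td^{s+1}(d\theta_k)^{2(t-s)}.\end{gathered}\tag{13}$$
Expanding $K^s$ into its $2^s$ terms, we get for $s,t\le\ell+1$
$$\alpha K^sB^t\chi=\mathbf 1_{s=0}(dT)^t+O(C^\ell n^{-1/5}).\tag{14}$$
The nonnegative matrix $B_+=B+d\chi(T+Q)\alpha$ dominates $K$ entrywise. Since $|\alpha x|\le Cn^{-1/2}|x|_2$, the same expansion shows that, for $t\le3\ell$,
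$$\|B_+^t\|\prec C^t,\qquad\text{every row of }B_+^t-B^t\text{ has Euclidean norm at most }n^{-2/5}.\tag{15}$$
Reversing walks gives, for $s\ge1$,
$$\langle\varphi,\alpha B^sx\rangle=\frac1n\sum_ex_e\,(B^{s-1}\chi\varphi)_{\bar e}.\tag{16}$$
Finally, apply $\alpha$ to $K^s=B^s-d\sum_{j<s}K^{s-1-j}\chi T\alpha B^j$. By (14), (16) and (13), for $1\le s\le\ell+1$,
$$\alpha K^s=\alpha B^s-dT\alpha B^{s-1}+O(n^{-1/6}),\qquad\|\alpha K^s\|\le Cd^{s/2}.\tag{17}$$

### 4.2 The linear recursion

For a nonempty set $S$ of directed edges, let $1_S$ be the projection on these coordinates and put $K_S=K(I-1_S)$.

**Lemma 2.** *We have $\|K^t\|\prec d^{t/2}$ and, simultaneously for all $S$, $\|K_S^t\|\prec|S|^Cd^{t/2}$.*

*Proof.* Let $B_0$ be the restriction of $B$ to directed edges. Let $p_k$ be the Euclidean unit vector proportional to $e\mapsto(B^\ell\chi\varphi_k)_{\bar e}$. By [4, Section 7, Propositions 19 and 20], for each sufficiently small $\kappa$ the following hold w.h.p.:

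- $|B_0^\ell x|_2\le(\log n)^Cd^{\ell/2}|x|_2$ for all $x$ orthogonal to $p_1,\dots,p_q$;
- $|B_0^\ell p_k|_2\le(\log n)^C\max(|d\theta_k|,\sqrt d)^\ell$;
- $|\langle p_k,p_l\rangle|\le n^{-1/6}$ for $k\ne l$.

If $|d\theta_k|>\sqrt d$, then (13) and (16) give $|\langle x,p_k\rangle|\le C\sqrt n\,|d\theta_k|^{-\ell}|\alpha B^{\ell+1}x|$. Decomposing $x$ along the $p_k$, we conclude that, for $t=\ell+1$ and all $x$,
$$\|B^tx\|\prec d^{t/2}\|x\|+|\alpha B^tx|.\tag{18}$$

Now write
$$K^tx=B^tx-d\sum_{s<t}B^{t-1-s}\chi T\alpha K^sx,$$
and expand each $\alpha K^sx$ in the $\varphi_k$. If $|d\theta_k|\le\sqrt d$, then (13) gives $\|B^j\chi\varphi_k\|\le C(j+1)d^{j/2}$. Otherwise it gives
$$B^j\chi\varphi_k=(d\theta_k)^{j-t}B^t\chi\varphi_k+O(d^{j/2}).$$
Together with (17), this shows that $K^tx=B^tx'+O(t^2d^{t/2}\|x\|)$ for some $x'$ with $\|x'\|\le C\|x\|$. By (17) again, $|\alpha B^tx'|\prec d^{t/2}\|x\|$. So (18) yields $\|K^{\ell+1}\|\prec d^{\ell/2}$.

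Splitting a general power into boundedly many blocks, and using (15) for the remainder, gives $\|K^t\|\prec n^{C\kappa}d^{t/2}$. The argument works with arbitrarily small $\kappa$, which proves the first claim. From now on $\kappa$ is fixed.

For $j\le\ell$, the rows of $K_S^j$ have Euclidean norm $O_\prec(d^{j/2})$, by (15). The identity $K_S^t=K^t-\sum_{j<t}K^{t-j}1_SK_S^j$ then gives $\|K_S^t\|\prec|S|^{1/2}d^{t/2}$ for $t\le\ell$. Splitting into blocks proves the second claim. ∎

For a $V$-valued vector $x$ and for $M\in E$, put
$$\|x\|_*=\max_{s\le\tau+J}\mu^{-s/2}|\alpha\tilde K^sx|,\qquad w(x)=\sum_{s=0}^\ell D^{-s}\Theta\alpha\tilde K^sx,\qquad Y_t(M)=\sum_{j<t}\tilde K^j\chi D^{-j}M.$$
By Lemma 2, $\|\tilde K^t\|\prec\mu^{t/2}$. Hence $\|x\|_*\prec\|x\|$, and $\|Y_t(M)-Y_s(M)\|\prec\mu^{-s/2}|M|$ for $0\le s\le t$. By (14), $w(\chi m)=\Theta m+O(n^{-1/6}|m|)$.

**Lemma 3.** *For $t\le\tau+J$ and all $x$,*
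$$\big\|L^tx-\tilde K^tx-Y_t(D^tw(x))\big\|\prec(n^{-c}\mu^t+\lambda^t)\|x\|_*.$$

*Proof.* With $m_s=\alpha L^sx$, we have
$$L^tx=\tilde K^tx+\sum_{s<t}\tilde K^{t-1-s}\chi Dm_s.$$
Applying $\alpha$ gives
$$m_t=Dm_{t-1}+\alpha\tilde K^tx+\sum_{s<t}\mathcal E_{t-1-s}Dm_s,\qquad\mathcal E_j=\alpha\tilde K^j\chi-\mathbf 1_{j=0}I.$$
Here $\sum_j\mu^{-j}\|\mathcal E_j\|\le n^{-c}$, by (14) for $j\le\ell$ and by Lemma 2 for $j>\ell$. Induction gives $|m_t|\le C\mu^t\|x\|_*$, and then
$$m_t=\sum_{s\le t}D^{t-s}\alpha\tilde K^sx+O_\prec(n^{-c}\mu^t\|x\|_*)=D^tw(x)+O_\prec\big((n^{-c}\mu^t+\lambda^t)\|x\|_*\big).$$
Substitute this in the first display. ∎

### 4.3 No message is large

Let each $F_s$ be either $F$ or $x\mapsto Tx$, chosen non-randomly. For an arbitrary sequence of arrays $c=(c_s)$, consider the *driven recursion*
$$X^0=\varepsilon z,\qquad X^{s+1}=KF_s(X^s)+\chi c_s.$$
BP is of this form, with $c_s=dT\alpha F(X^s)-dQ\alpha f(X^s)$. Put
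$$b_t(c)=\varepsilon\mu^{t/2}+\max_{s<t}\mu^{(t-s)/2}|c_s|.$$

**Lemma 4.** *Fix $\gamma>0$. Then $\|X^t\|_\infty\prec b_t(c)$, simultaneously for all $c$ and $t$ such that $b_t(c)\le n^{-\gamma}$.*

*Proof.* Each step is $C\log n$-Lipschitz in the maximum norm. We may therefore round the $c_s$ towards zero to a grid of mesh $e^{-\log^2n}$. This leaves $\exp(O(\log^3n))$ sequences.

Fix $\eta>0$, small compared with $\min(\gamma,1)$. Put $\theta'=(1+\theta)/2$ and $N=\lceil\log^3n\rceil$. Take $h=\lceil C\log\log n\rceil$, with $C$ so large that $\theta'^hNh^2\to0$.

*A counting argument.* Consider $N$ edges $\{i_r,j_r\}$ of the graph $G$, with distinct $i_r$. Let $G'$ be obtained by deleting them, and suppose that all $j_r$ are within distance $h$ of a vertex $o$ in $G'$. Let $X'$ be the driven recursion on $G'$, with the same $z$ and $c$. We claim that w.h.p., for all such choices and all $t$ and grid sequences $c$, some index $r$ has both of the following properties.

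(i) The vertex $i_r$ is not among the $n^{1-\eta}$ vertices with the largest $|X'^t_i|$.

(ii) The ball of radius $\ell+1$ about $i_r$ in $G'$ is a tree, and contains no $j_{r'}$ and no other $i_{r'}$.

Fix $\sigma,z,c,t,o$ and a graph $G'$ satisfying (L1), a property inherited from $G$. There are $n^{o(N)}$ choices of the $j_r$. Group the $i_r$ into clusters, by linking those within distance $\ell+1$ in $G'$. A cluster of size $m\ge2$ can be placed in at most $n(Nn^{1/10})^{m-1}$ ways. If the claim fails, each singleton lies in a specified set of at most $2n^{1-\eta}$ vertices. So there are at most $n^{(1-\eta+o(1))N}$ offending choices.

For each of them, $G'$ with the edges added has at most $(C/n)^N$ times the probability of $G'$. Summing over $G',o,t,c$ bounds the failure probability by $e^{O(\log^3n)}n^{-(\eta-o(1))N}$, which tends to zero.

*The induction.* Put $\bar b_s=e^{\eta s/A}b_s(c)$ and $U_s=n^{2\eta}\bar b_s$, so that $U_s\le n^{3\eta}b_s(c)$ and
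$$U_{s+1}\ge\sqrt\mu\,e^{\eta/A}U_s.$$
We show that $\|X^s\|_\infty\le U_s$. For $s\le h$ this follows from the Lipschitz bound. Assume it for $s<t+h$, where $t\ge1$. The nonlinear terms are then polynomially smaller than the linear ones. Lemma 2 and variation of constants give $\|X^s\|\prec\bar b_s$. Hence, coordinatewise,
$$|X^{t+h}|\le\theta'^hB^h|X^t|+O_\prec(\bar b_{t+h}).$$

Call an edge $e$ *large* if $|X^t_e|>n^{-\eta_1}U_t$, where $\eta_1=\eta\kappa/(2A)$. At a coordinate with tail $o$, the term $B^h|X^t|$ is a sum over $n^{o(1)}$ non-backtracking walks of length $h$ from $o$. If at most $CNh^2$ of them end in a large edge, the required bound $U_{t+h}$ follows.

Otherwise, consider the union of the walks that end in large edges. It has at most one cycle. If it had fewer than $N$ leaves other than $o$, a breadth-first tree would show that it has at most $(N+2)h+1$ vertices. It would then carry at most $(2h+1)((N+2)h+1)$ walks. So there are $N$ leaves $i_r$, with large pendant edges $i_r\to j_r$. Delete these edges and take $r$ as in the claim. We show that $i_r\to j_r$ cannot be large.

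Let $S$ consist of both orientations of the deleted edges. Extend $X'$ to $S$ by $X'^0=X^0$ and $X'^s_{i\to j}=X'^s_i$ for $s\ge1$. Then $\delta^s=X^s-X'^s$ satisfies
$$\delta^{s+1}=K_S\big(F_s(X^s)-F_s(X'^s)\big)+B1_SF_s(X^s),\qquad\delta^0=0.$$
By Lemma 2,
$$|\delta^s|_2\prec\sum_{j<s}\mu^{(s-j)/2}\big(U_j+(U_j+|\delta^j|_2)|\delta^j|_2\big).$$
Since the $U_j$ are polynomially small, $|\delta^s|_2\prec U_s$. In particular $\|X'^t\|\prec\bar b_t$, and (i) gives $|X'^t_{i_r}|\prec n^{\eta/2}\bar b_t$.

By (ii), no walk of length at most $\ell$ feeding into $i_r\to j_r$ comes from $S$. Expand the last $\ell$ steps, using (15) and the bound on the rows of $B^\ell$. This gives
$$|\delta^t_{i_r\to j_r}|\prec\mu^{\ell/2}U_{t-\ell}+n^{-2/5}U_t\prec n^{-2\eta_1}U_t,$$
where the first term is absent if $t<\ell$. Both bounds are polynomially smaller than $n^{-\eta_1}U_t$. So the edge is not large, a contradiction. ∎

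### 4.4 Neighbouring messages carry independent noise

Put $\Gamma_t=d^{-t}K^t(K^t)^*$ and $y_t=d^{-t}B^t\chi1$.

**Lemma 5.** *There is $c_0>0$ such that the following hold w.h.p.*

(a) *For all but $n^{1-c_0}$ vertices $o$, we have $|\Gamma_t(e,e')|\le n^{-c_0}$ for all $t$ and all distinct edges $e,e'$ directed towards $o$ whose tails have the same distance $j\le c_0\log n$ from $o$.*

(b) *For all $t$, $\|\operatorname{diag}\Gamma_t-y_{\min(t,\ell)}\|\le n^{-c_0}$.*

*Proof.* Fix $o$ and $1\le j\le\ell$. Delete all edges incident to vertices within distance $j-1$ of $o$. Let $S$ be the set of their orientations, $G'$ the remaining graph, and $K'$ its centred matrix. Thus $K'$ is the restriction of $K_S$ to the coordinates outside $S$. Let $1_{i'}$ be the indicator of the coordinates of $G'$ with tail $i'$. Consider the $n\times n$ matrices
$$\mathcal A_t(i,i')=(K'^t1_{i'})_i,\qquad\mathcal C_t(i,i')=(K'^t(K'^t)^*)(i,i').$$

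In any $n\times n$ matrix, at most $n^{3/2}$ entries exceed $n^{-1/4}$ times its norm. Condition on the labels, on the exploration up to distance $j-1$, and on $G'$. The edges from the last explored generation to the rest are still independent, with probabilities at most $C/n$. If the explored set has at most $n^{1/100}$ vertices, the probability that two distinct vertices at distance $j$ index such an entry is $O(n^{-0.48})$.

Call $o$ *good* if this happens for no $j$ and $t$, and its ball of radius $10\ell$ is a tree. By Markov's inequality and (L1), w.h.p. all but $n^{2/3}$ vertices are good.

Let $o$ be good, and let $e$ be directed towards $o$ with tail $i$ at distance $j$. Take row $e$ in the identity
$$K^t=K_S^t+\sum_{s=1}^tK_S^{s-1}K1_SK^{t-s}.$$
For $e''\in S$, the entry $(K_S^{s-1}K)(e,e'')$ vanishes if $s=1$. Otherwise it equals $\mathcal A_{s-1}(i,i')$, where $i'$ is the head of $e''$. If $i'\ne i$ is at distance $j$, this is small because $o$ is good. If $i'$ is closer, it is isolated in $G'$, and $|K'1_{i'}|_2\le Cn^{-1/2}$. Only $e''=\bar e$ remains. Writing $r_s(e)=\mathcal A_{s-1}(i,i)$ for $s\ge2$ and $r_1(e)=0$, we get for $t\ge1$, in Euclidean norm,
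$$K^t(e,\cdot)=K'^t(i,\cdot)+\sum_{s=1}^tr_s(e)K^{t-s}(\bar e,\cdot)+O_\prec(|S|^Cn^{-1/4}d^{t/2}).\tag{19}$$

It remains to bound the returns $r_s(e)$. Put $\omega=d^{-1/2}e^{-1/(100A)}$ and $[a]=\sum_{1\le t\le A\log n}\omega^t|a_t|$. This norm is submultiplicative under convolution. Define $\varrho(e)=[K^\cdot(e,\bar e)]$ for every edge, so that $\varrho(e)\prec1$.

Let $e,e'$ both be as in (19). No walk of length $1\le t\le\ell$ leads from $\bar e'$ to $\bar e$. Thus $[K^\cdot(\bar e,\bar e')]\le n^{-c}$, by (15) for $t\le\ell$ and by Lemma 2 for $t>\ell$. Evaluating (19) at $\bar e$, and then at $\bar e'$ with $e'\neq e$, gives
$$[r(e)]\le2\varrho(e)+O_\prec(|S|^Cn^{-1/4}),\qquad[K^\cdot(e,\bar e')]\le2n^{-c}\varrho(e)+O_\prec(|S|^Cn^{-1/4}).\tag{20}$$

Now take $j=1$. Expanding the first and last steps, for $t\ge2$,
$$K^t(o\to k,k\to o)=\sum_{i,i'\in\partial o\setminus k}K^{t-2}(i\to o,o\to i')+O_\prec(n^{-1/2}d^{t/2}).$$
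By (20), the terms with $i\ne i'$ are negligible at good vertices. Hence, coordinatewise on the edges,
$$\varrho\le(1+o(1))\,\omega^2B\varrho+\vartheta,\qquad\|\vartheta\|\prec n^{-1/6},$$
where $\vartheta\ge0$ includes the vertices that are not good. Since $\omega^2d<1$ and $\|B^t\|\prec d^t$, iterating $C\log n$ times gives $\|\varrho\|\prec n^{-1/6}$. So $\varrho(e)\le n^{-1/12}$ for all but $O_\prec(n^{5/6})$ edges.

Suppose that $o$ is good and has no exceptional edge within distance $j$. Since $\omega^{-t}\le n^{1/100}d^{t/2}$, (19), (20) and the bound on the entries of $\mathcal C_t$ give $|\Gamma_t(e,e')|\prec|S|^Cn^{-1/15}$. As $|S|\prec d^j$, this proves (a) for small $c_0$.

The case $j=1$ of (a) implies
$$\|\operatorname{diag}\Gamma_{t+1}-d^{-1}B\operatorname{diag}\Gamma_t\|\prec n^{-c_0/2}.$$
By (13), $y_{\min(t,\ell)}$ satisfies the same recursion, with error $O(d^{-\ell/2})$ and the same initial value. Since $\|d^{-t}B^t\|\prec1$, part (b) follows after decreasing $c_0$. ∎

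### 4.5 Proof of Theorem 2

Put $Z^t=\varepsilon\tilde K^tz$, and
$$W_n=\sqrt n\,w(z),\quad M_t=\varepsilon n^{-1/2}D^tW_n,\quad a_t=\varepsilon n^{-1/2}\mu^t,\quad b_t=\varepsilon\mu^{t/2}+a_t.$$
Then $a_t\asymp\mu^{t-\tau}$, and $b_t^2\le Ca_t$ for $t\le\tau+J$. By (17), the sum defining $w$ telescopes:
$$w=\big((dT)^{-\ell}\Pi\alpha B^\ell\big)\otimes\Pi+O(n^{-1/6}).$$
By (16) and (13), the conditional covariance of $W_n$ is $\sum_{s=1}^\ell\mu^{-s}I+o(1)$, as asserted. Gaussian tail bounds and Lemma 2 give
$$\|Z^t\|_\infty\prec\varepsilon\mu^{t/2},\qquad\|Z^t\|_*\prec\varepsilon\mu^{t/2}n^{-1/2}.$$

Fix a small $\beta>0$, and put $k=\lfloor\beta\log n\rfloor$ and $t_0=\tau-k$. Define a comparison process by $\tilde X^t=Z^t$ for $t<t_0$, by
$$\tilde X^{t_0}=Z^{t_0}+\chi M_{t_0},$$
and by (3) afterwards. It too is a driven recursion, with $F_s=T$ for $s<t_0$. We show that $X$ is close to $\tilde X$, and then that $\tilde X$ follows density evolution.

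Let $\gamma>0$ be small compared with $\beta$. In Steps 1–3 we consider times with $a_t\le n^{-\gamma}$. Exponents $c$ may depend on $\beta$, but not on $\gamma$.

*Step 1: a priori bounds.* We claim that
$$\|X^t\|_\infty+\|\tilde X^t\|_\infty\prec b_t,\qquad\|X^t-Z^t\|\prec a_t.\tag{21}$$
Lemma 3 gives $\|L^t\varepsilon z-Z^t\|\prec a_t$. Suppose that $\|X^s\|\le n^\eta b_s$ for $s<t$, with $\eta$ small compared with $\gamma$. Since $|c_s|\le C\|X^s\|$, Lemma 4 gives $\|X^s\|_\infty\le n^{2\eta}b_s$ for $s\le t$. By (11), (12) and the bound $\|L^j\|\prec\mu^j$ from Lemma 3,
$$\|X^t-L^t\varepsilon z\|\le n^{4\eta}\sum_{s<t}\mu^{t-s}b_s^2\le n^{5\eta}b_t^2.$$
This closes the induction. The same argument applies to $\tilde X$ from time $t_0$.

*Step 2: early nonlinear terms do not change the signal.* We claim that
$$|w(\mathcal N(X^s))|\prec n^{-c}a_s,\qquad s<t_0.\tag{22}$$
The term containing $N_f$ is $\chi$ applied to a constant array of size $O_\prec(a_s)$. It satisfies (22), because $\Theta$ annihilates constant arrays.

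Let $N_2$ be the quadratic Taylor term of $F$. By (21),
$$\|N_F(X^s)-N_2(Z^s)\|\prec b_sa_s\le n^{-c}a_s.$$
The Gaussian Poincaré inequality and Lemma 2 show that, given the labelled graph, $w(BN_2(Z^s))$ has variance $O_\prec(a_s^2/n)$. Its conditional mean is $w(B\operatorname{diag}\Gamma_s\otimes x_s)$, for a non-random $x_s\in V$ with $|x_s|\le C\varepsilon^2\mu^s\le Ca_s$.

By Lemma 5(b), we may replace the diagonal by $y_{\min(s,\ell)}$. By (14), the result is $d\,\Theta(1\otimes x_s)+O(n^{-1/6}a_s)$, and the first term is zero. This proves (22).

*Step 3: comparison.* Apply Lemma 3 to $\varepsilon z$, to $Z^{t_0}$ and to $\chi M_{t_0}$. For $t\ge t_0$, both $L^t\varepsilon z$ and $L^{t-t_0}\tilde X^{t_0}$ equal
$$Z^t+Y_{t-t_0}(M_t)+O_\prec\big(a_t(n^{-c}+(\lambda/\mu)^{t-t_0})\big).$$
By Lemma 3, (22) and the bound $\|\mathcal N(X^s)\|\prec a_s$, the sum $\sum_{s<t_0}L^{t-1-s}\mathcal N(X^s)$ is covered by the same error term. So $e_t=\|X^t-\tilde X^t\|/a_t$ satisfies, by (12) and (21),
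$$e_t\prec n^{-c}+(\lambda/\mu)^{t-t_0}+\sum_{t_0\le s<t}\sqrt{a_s}\,e_s.$$
Multiply by $\sqrt{a_t}$ and sum. Since $\sum\sqrt{a_t}\le Cn^{-\gamma/2}$, the last term is absorbed. Moreover,
$$\sum_{t=t_0}^\tau\sqrt{a_t}\,(\lambda/\mu)^{t-t_0}\le Ce^{-ck}.$$
We obtain $\sum\sqrt{a_s}\,e_s\prec n^{-c}$, and hence $\|X^t-\tilde X^t\|\prec n^{-c}$.

Only $O(\gamma\log n)$ steps remain until $\tau+J$. Each multiplies coordinatewise differences by at most $CB_+$, so by (15) they cost a factor $n^{C\gamma}$ in total. Choosing $\gamma$ small, we get
$$\max_{t_0\le t\le\tau+J}\|X^t-\tilde X^t\|\xrightarrow{\mathbb P}0.\tag{23}$$

*Step 4: density evolution.* Now exponents and constants do not depend on $\beta$. Put $v=\varepsilon^2\mu^{t_0}$. Fix a non-random $M\in E$ with $|M|\le1$, and let $\nu^j=\mathcal R^j\nu^0(M,v)$ for $j\le k+J$. Let $\hat X^j$ follow (3) from $Z^{t_0}+\chi M$, with the last term replaced by its deterministic counterpart for $\nu^j$ in (4).

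If the ball about $o$ is a tree, then $\hat X_o^j$ is a $C^j$-Lipschitz function of each of the $O_\prec(d^j)$ inputs $Z_e^{t_0}$ at depth $j$. (For $j=0$ the only input is $Z_o^{t_0}$.) Given the labelled graph, these inputs are jointly Gaussian, with covariances
$$v\,\Gamma_{t_0}(e,e')\,(T/\theta)^{2t_0}.$$
By Lemma 5, for all but $n^{1-c+C\beta}$ vertices $o$, these are within $n^{-c}$ of $v\,\mathbf 1_{e=e'}\,y_\ell(e)\,\Pi$. For nonnegative definite matrices, $\|\Sigma^{1/2}-\Sigma'^{1/2}\|\le\|\Sigma-\Sigma'\|^{1/2}$. So the inputs can be coupled with independent variables $\sqrt{v\,y_\ell(e)}\,\zeta_e$, with total $L^2$ error at most $n^{C\beta-c}$.

Let $g(a,x)$ be bounded and Lipschitz. For these vertices, $\mathbb E_zg(\sigma_o,\hat X_o^j)$ is thus within $n^{C\beta-c}$ of a bounded function of the ball of radius $j+\ell$. Apply (L2) to this function. On the tree, the $y_\ell(e)$ are normalised generation sizes of disjoint subtrees. They are independent of the labels, and within $O(d^{-\ell/2})$ in $L^2$ of independent copies of $\Lambda$.

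Finally, the average of $g(\sigma_o,\hat X^j_o)$ over $o$ is $n^{C\beta-1/2}$-Lipschitz in $z$, so Gaussian concentration applies. On the events of the preceding lemmas, and except with probability $O(n^{-1/20})$, we get
$$\Big|\frac1n\sum_og(\sigma_o,\hat X_o^j)-\sum_a\pi_a\int g(a,x)\,\nu^j_a(dx)\Big|\le n^{C\beta-c}.\tag{24}$$

Taking for $g$ the components of $f$ shows that $\hat X$ satisfies (3) itself, up to errors $n^{C\beta-c}$. By (15), the estimate (24) therefore also holds, with a larger $C$, for BP started from $Z^{t_0}+\chi M$.

Both averages in (24) are $n^{C\beta}$-Lipschitz in $M$. For small $\beta$, a union bound over $j$ and a net of $n^{C'\beta}$ values of $M$ makes their difference $o(1)$ uniformly. We may then substitute the random value $M=M_{t_0}$.

For $j\ge k/2$, (8) and the tightness of $W_n$ show that $\nu^j$ is within $o(1)$ of $H(M_{t_0+j},\varepsilon^2\mu^{t_0+j})$ in probability. With (23), this proves the assertion for Lipschitz $g$ and $t\ge t_0+k/2$. At earlier times both laws tend to $\delta_0$, by (21) and the continuity of $H$. Continuous functions on the simplex are uniform limits of Lipschitz ones, which completes the proof. ∎

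### 4.6 Proof of Corollary 1

Let $\Delta(M)$ be the mean of $|\psi-\pi|_1$ under $H(M,0)$. It is continuous and vanishes at $0$. By (10), there are $r,c_1>0$ such that
$$|\Omega(M,0)|\ge|M|/2,\qquad\Delta(M)\ge c_1|M|\qquad\text{for }|M|\le r.$$
Put $\rho=c_1r/(2\mu)$. Choose $r'>0$ such that $\Delta(M)<\rho/2$ for $|M|<r'$.

The norm $|M_t|$ is multiplied by exactly $\mu$ at each step, and the limit law of $W_n$ has no atom at zero. So, with probability arbitrarily close to one for large $J$ and $n$, some $t\le\tau+J$ has $r/\mu<|M_t|\le r$. There $\Delta(M_t)\ge2\rho$.

Since $\varepsilon^2\mu^{\tau+J}\to0$, Theorem 2 shows that BP has stopped by then, at a time with $r'\le|M_t|\le r$. At that time $|\Omega(M_t,0)|\ge r'/2$. By Theorem 2 again, the array of community averages of $\psi_i^t$ is bounded away from the constant arrays. ∎

### 4.7 Proof of Corollary 2

At $t=\tau+j$, the arguments of $H$ are $v(D/\mu)^tW_n$ and $v=\mu^t/n\in(\mu^{j-1},\mu^j]$. By Section 3.4, we can choose $j$ so that $\langle g,H(vM_*,v)\rangle$ is within $\delta/3$ of $\mathbb Eg(\sigma,\psi_*)$ for all $v\ge\mu^{j-1}$.

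The isometry $D/\mu$ fixes $M_*$. By the continuity of $H$ and Theorem 2, it thus suffices that $W_n$ fall in a fixed small ball about $M_*$. The conditional probability of this event converges to a positive number. ∎

## 5 The relation to actual runs

The stopping rule of Corollary 1 uses only the outputs of BP, and a run takes $O(n\log n)$ arithmetic operations. To obtain a partition, draw $\hat\sigma_i$ from $\psi_i^t$, independently for each $i$. The resulting confusion matrix has rows that differ by a constant.

For communities of equal size, this implies agreement on a fraction $1/q+c'$ of the vertices after the best relabelling. Indeed, the agreement averages to $1/q$ over all relabellings, and it can be the same for all of them only if the rows coincide. For $q=2$, this is the assertion of [16, Conjecture 7.1(2)]. For planted $q$-colourings with $q\ge3$ we have $\theta=1/(q-1)$, so BP finds a labelling correlated with the planted one for every $d>(q-1)^2$.

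Theorem 2 also shows how the size of the perturbation matters. A weak Bayesian message has mean and variance of the same order, as on the ray $H(vM_*,v)$. A random start gives a mean of order $\varepsilon/\sqrt n$ and a variance $\varepsilon^2$, and both are multiplied by $\mu$ at each step. They balance precisely when $\varepsilon\asymp n^{-1/2}$.

At this scale, Corollary 2 shows that boundedly many independent runs contain, with probability as close to one as desired, a run whose loss $\langle g\rangle$ is within $\delta$ of that of $\psi_*$. Where the nontrivial fixed point is unique, $\psi_*$ is the same as the fixed point obtained from perfect boundary information. For two symmetric communities this holds throughout (2), and it is the information-theoretic optimum [17], [20]. For uniqueness with more communities, see [9].

We have not shown that a single run approaches $\psi_*$ with probability tending to one, or that $\psi_*$ is optimal in every model. The first question leads to the behaviour of $\mathcal R^jH(M,v)$ as $j\to\infty$ away from the Bayesian ray. Perturbations much larger than $n^{-1/2}$, sequential updates and unknown parameters also lie outside Theorem 2.
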